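\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bl}{\mathbf{l}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\W}[1]{{:}#1{:}}

\begin{document}

\title[Time correlations of the Airy$_\beta$ dynamics]
{Time correlations of the stochastic dynamics of Airy random point fields for all $\beta>0$}
\author{Claude}
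\date{Autonomous unpublished manuscript}

\begin{abstract}
The Airy$_\beta$ line ensemble is the stationary soft-edge limit of Dyson's Brownian motion.
For every $\beta>0$, we prove that the covariance of any two of its particles at time distance $t$ is
$(2/\beta)t^{-2}+O(t^{-4})$. We obtain complete asymptotic expansions of this covariance and of the
two-time distribution function, with coefficients computed from the one-time law by an explicit recursion.
Such expansions were known for $\beta=2$ from the determinantal structure.

The expansion of the covariance also determines it exactly: the Borel transform of the series is an entire
function, whose Laplace transform is the covariance at every time. For $\beta=1,2,4$, it follows that the
generator of the infinite-dimensional diffusion of Osada and Tanemura has purely absolutely continuous
spectrum on the orthogonal complement of the constants.
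\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{s:1}

The Gaussian ensemble with inverse temperature $\beta>0$ is the probability measure
\begin{equation}\label{e:m}
m_N(d\lambda)=\frac1Z\prod_{i<j}|\lambda_i-\lambda_j|^\beta
\exp\Big(-\frac{\beta N}{4}\sum_{i=1}^N\lambda_i^2\Big)\,d\lambda
\end{equation}
on $\R^N$. For $\beta=1,2,4$, it describes the eigenvalues of the GOE, GUE and GSE.
The points fill $[-2,2]$ according to the semicircle law, and those near the right endpoint are at
distances of order $N^{-2/3}$. We order them as $\lambda_1\ge\dots\ge\lambda_N$ and write throughout
\[
\alpha=2/\beta,\qquad \ep=N^{-1/3},\qquad X_i=\ep^{-2}(\lambda_i-2).
\]
In these coordinates, Dyson's reversible dynamics for \eqref{e:m} are
\begin{equation}\label{e:sde}
dX_i(t)=\sqrt{2\alpha}\,dB_i(t)
+2\Big(\sum_{j\ne i}\frac1{X_i(t)-X_j(t)}-N^{1/3}-\frac{X_i(t)}{2N^{1/3}}\Big)dt .
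\end{equation}

Two terms of the drift diverge with $N$. Osada and Tanemura \cite{OT} observed that $N^{1/3}$ is exactly
the force exerted at the edge by the semicircle density. They showed that, after this cancellation,
integration by parts for \eqref{e:m} survives the limit $N\to\infty$. For $\beta=1,2,4$, they thereby found
and solved the infinite-dimensional stochastic differential equation (ISDE) of the limit dynamics.
The limit of the stationary solution of \eqref{e:sde} is now known to exist for $\beta\ge1$ \cite{La} and
for all $\beta>0$ \cite{GXZ,HZ}. It is called the Airy$_\beta$ line ensemble, and we denote it by
$\A=(\A_i(t))_{i\in\N}$. The law of $\A(0)$ is the Airy$_\beta$ random point field \cite{RRV}.

How fast does $\A$ forget its initial state? Suppose $\beta=2$, so that $\A_1$ is the Airy process.
Pr\"ahofer and Spohn \cite{PS} found that its covariance decays like $t^{-2}$.
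Adler and van Moerbeke \cite{AvM} and Widom \cite{Wi} expanded the two-time distribution function up to
$t^{-4}$. Shinault and Tracy \cite{ST} expressed all orders through Painlev\'e II. They also found by
computation that, up to $t^{-10}$, only the Tracy--Widom density and its derivatives appear, and hence that
the coefficients of the covariance involve only the Tracy--Widom moments.
These works depend on the integrable structure at $\beta=2$.

Much less is known for other $\beta$. For $\beta=1$, simulations of Bornemann, Ferrari and Pr\"ahofer
\cite{BFP} indicate a polynomial decay. The Gaussian limit $\beta=\infty$ was solved by Gorin and Kleptsyn
\cite{GK}. For general $\beta$, Gorin, Xu and Zhang \cite{GXZ} computed the joint moments of the sums
$\sum_i e^{k\A_i(t)}$, and Gorin and Zhang \cite{GZ} obtained the Gaussian free field on large scales.
These two results concern linear statistics rather than individual particles. The edge homogenization of
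Landon and Xian \cite{LX} describes the difference of two coupled finite systems started from generalized
Wigner matrices. To our knowledge, the asymptotics of $\Cov(\A_1(0),\A_1(t))$ have not been determined for
any finite $\beta\ne2$.

Our aim is to solve this problem for all $\beta>0$. In particular, we prove
\begin{equation}\label{e:lead}
\Cov(\A_i(0),\A_j(t))=\frac{2}{\beta}\,\frac1{t^2}+O(t^{-4})\qquad(i,j\in\N).
\end{equation}

We first explain informally where \eqref{e:lead} comes from. The generator of \eqref{e:sde} has eigenvalues
$-\ep n$, $n=0,1,2,\dots$. Its eigenfunctions are the Wick products $\W{p_{l_1}\cdots p_{l_m}}$,
$l_1+\dots+l_m=n$, of the power sums $p_l=\sum_i\lambda_i^l$. Only degrees $n$ of order $N^{1/3}$ matter, and
in this range the Wick products are almost orthogonal, with $\|\W{p_l}\|_2^2\approx\alpha l$.
Integration by parts gives
\begin{equation}\label{e:heur}
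\E[X_i\,\W{p_l}]=\alpha\ep\,\E[\W{\lambda_i^{l-1}}]\approx\alpha\ep l ,
\end{equation}
because $\W{\lambda_i^{l-1}}$ is close to the Chebyshev polynomial of the semicircle law, whose value at the
edge is $l$. The terms with $m=1$ thus contribute $\sum_l\alpha\ep^2l\,e^{-t\ep l}\approx\alpha t^{-2}$.

To make this exact, we integrate by parts in the finite system against the eigenfunctions. As in \cite{OT}, the
semicircle cancels the divergent drift. The cancellation here takes the
form of a second difference in $l$, and what remains is a closed recursion for the coefficients of an
observable, which has a limit as $N\to\infty$.

Theorem \ref{t:1} gives the resulting exact formula for the covariance of polynomial observables.
Theorem \ref{t:2} specializes it to individual particles and contains \eqref{e:lead}.
Theorem \ref{t:3} identifies the spectral type of the dynamics.
Theorem \ref{t:4} expands the two-time distribution function. It shows that the form found in \cite{ST} up
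to the tenth order holds at all orders and for all $\beta$.

Theorem \ref{t:4} has two further requirements. The first is a key estimate, which bounds the low-energy
part of an observable by the low-energy parts of its derivatives (Proposition \ref{p:key}). The second is a
bound, uniform in $N$, on iterated logarithmic derivatives of \eqref{e:m} (Lemma \ref{l:log}). This is the
analogue for general $\beta$ of the central estimate of \cite{OT}, and we derive it from the local law of
Bourgade, Mody and Pain \cite{BMP}.

The Wick products are combinations of the generalized Hermite polynomials \cite{BF,Ro}. We handle them with
Dunkl operators \cite{Du}, which were applied to $\A$ in a different way in \cite{GXZ}. The operator
$\mathsf L$ of Section \ref{s:32} is a form of the Lax operator of Nazarov and Sklyanin \cite{NS}, and the
cutting and joining terms of our recursion resemble those of the loop equations in \cite{CE}.
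Chebyshev modes are known to diagonalize the global fluctuations of the dynamics \cite{CD}.
In the bulk, density correlations for rational $\beta$ were expanded in eigenfunctions by Ha \cite{Ha}.

Section \ref{s:2} states the results. Section \ref{s:3} contains the estimates for the finite particle
systems, and Section \ref{s:4} deduces the theorems. The first terms of the recursion are computed in
Section \ref{s:5} (Appendix).

\section{Main results}\label{s:2}

Fix $\beta>0$. Let $X^N$ be the stationary solution of \eqref{e:sde}, taken in the sense of \cite{CL} when
$\beta<1$. We use the following known fact \cite{GXZ,HZ}, which also fixes our normalization of $\A$:
\begin{equation}\label{e:conv}
(X^N_i(t))_{i,t}\longrightarrow(\A_i(t))_{i,t}\quad\text{in finite-dimensional distributions.}
\end{equation}
(In \cite{GXZ}, Dyson's Brownian motion starts from the origin; a deterministic change of space and time
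turns it into $X^N$.) For $\beta=2$, our time scale is that of \cite{PS}. For $\beta=1,2,4$, the process
$\A(\beta t/4)$ is the stationary solution of the ISDE constructed in \cite{OT}; see
\cite[Theorem 2.7]{OT} and \cite{KO}.

Let $\cC_d$ be the set of smooth functions on $\R^d$ all of whose derivatives grow at most polynomially.
For $F\in\cC_d$, we write $F(X)=F(X_1,\dots,X_d)$ and $\langle F\rangle=\E[F(\A(0))]$, and we set
\[
C_{F,G}(t)=\Cov\big(F(\A(0)),G(\A(t))\big),\qquad L_k=\sum_{i=1}^d x_i^k\partial_i\quad(k\ge0).
\]
For a word $\bk=(k_1,\dots,k_r)$ of length $r\ge0$, let
\[
L_\bk=L_{k_r}\cdots L_{k_1},\qquad |\bk|=k_1+\dots+k_r,\qquad \wt(\bk)=r+2|\bk| .
\]
Similarly, $|\ba|$ is the sum of the entries of a tuple $\ba=(a_1,\dots,a_m)$, which may be empty.
We write $\ba^j$ for $\ba$ with $a_j$ removed. For a function $g$ of tuples, let
\begin{equation}\label{e:B}
\cB g(s,\ba)=(\alpha-1)s\,g(s,\ba)+\int_0^s g(s-b,b,\ba)\,db+\alpha\sum_{j=1}^m a_j\,g(s+a_j,\ba^j).
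\end{equation}

We define functions $f^w_F$ and $g^w_{F,k}$ by recursion in the integer $w$.
Let $f^0_F(\emptyset)=\langle F\rangle$, let $f^w_F(\emptyset)=0$ for $w\ge1$, and let $g^w_{F,k}=0$ for
$w\le0$. We always put $f^w_F(a,\ba)=g^w_{F,0}(a,\ba)$. For $w\ge1$, let
\begin{equation}\label{e:rec}
g^w_{F,k}(a,\ba)=\alpha a\,f^{w-1}_{L_kF}(\ba)
+\int_0^a(a-s)\big(g^{w-2}_{F,k+1}-\cB g^{w-3}_{F,k}\big)(s,\ba)\,ds .
\end{equation}
The following properties are immediate by induction. On $m$-tuples, $f^w_F$ is a homogeneous polynomial of
degree $w$ divisible by $a_1\cdots a_m$, so it vanishes if $m>w$. Its coefficients are linear combinations of
the numbers $\langle L_\bk F\rangle$, $\wt(\bk)\le w$, with universal coefficients in
$\alpha^m\mathbb Q[\alpha]$.

Let $\mathsf M$ be the measure on $\bigsqcup_{m\ge1}(0,\infty)^m$ whose $m$th part is
$\frac{1}{\alpha^m m!}\prod_{j}\frac{da_j}{a_j}$. We set
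\begin{equation}\label{e:c}
c_{w,w'}(F,G)=\int f^w_F\,f^{w'}_G\,e^{-|\ba|}\,d\mathsf M,\qquad
c_n(F,G)=\sum_{\substack{w,w'\ge1\\ w+w'=n}}c_{w,w'}(F,G).
\end{equation}
Each $c_n$ is a finite sum of Gamma integrals and depends only on the law of $\A(0)$.

\begin{theorem}\label{t:1}
Let $\beta>0$, and let $F$ and $G$ be polynomials on $\R^d$.

\noindent{\rm(1)} The series $f_F=\sum_w f_F^w$ converges locally uniformly on each $[0,\infty)^m$ to a
symmetric function. We have $f_F\in L^2(\mathsf M)$, and for all $t\ge0$
\begin{equation}\label{e:ff}
C_{F,G}(t)=\int f_F(\ba)f_G(\ba)\,e^{-t|\ba|}\,\mathsf M(d\ba).
\end{equation}
{\rm(2)} The function $\sigma_{F,G}(E)=\sum_{n\ge2}c_n(F,G)E^{n-1}/(n-1)!$ is entire and integrable on
$[0,\infty)$, and for all $t\ge0$
\begin{equation}\label{e:lap}
C_{F,G}(t)=\int_0^\infty e^{-tE}\sigma_{F,G}(E)\,dE .
\end{equation}
\end{theorem}

We call $f_F$ the form factor of $F$. We now take $F=x_i$ and $G=x_j$, and write
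$\mu_{i,k}=\E[\A_i(0)^k]$.

\begin{theorem}\label{t:2}
Let $\beta>0$ and $i,j,M\in\N$. As $t\to\infty$,
\[
\Cov(\A_i(0),\A_j(t))=\sum_{n=2}^{M-1}c_n(x_i,x_j)\,t^{-n}+O(t^{-M}).
\]
Here $c_n(x_i,x_j)$ is a linear combination of the products $\mu_{i,k}\mu_{j,k'}$, $k+k'\le n/2-1$, with
universal coefficients in $\mathbb Q[\alpha]$. In particular,
\begin{multline}\label{e:cov}
\Cov(\A_i(0),\A_j(t))=\frac2\beta\Big(\frac1{t^2}+\frac{\mu_{i,1}+\mu_{j,1}}{t^4}
+\frac{4(1-2/\beta)}{t^5}\\
+\frac{\mu_{i,2}+\mu_{j,2}+\frac{10}3\mu_{i,1}\mu_{j,1}}{t^6}\Big)+O(t^{-7}).
\end{multline}
\end{theorem}

\begin{remark}
(1) For $\beta=2$ and $i=j=1$, \eqref{e:cov} agrees with \cite{ST}, as does the coefficient of $t^{-8}$
computed in Section \ref{s:5}. The odd power $t^{-5}$ occurs exactly when $\beta\ne2$.

\noindent(2) In the time scale of the ISDE of \cite{OT}, the leading term is $32\beta^{-3}t^{-2}$.

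\noindent(3) The covariance of the Airy$_1$ process of flat KPZ growth is
$\exp(-(4/3+o(1))t^3)$ \cite{BBF}. Hence \eqref{e:cov} with $\beta=1$ confirms the numerical finding of
\cite{BFP} that this process is not the edge limit of the GOE dynamics.
\end{remark}

We next consider the spectral type. Let $\mathsf P_\beta$ be the law of $\A(0)$.

\begin{theorem}\label{t:3}
Let $\beta>0$. The map $F\mapsto(\langle F\rangle,f_F)$ extends to an isometry from $L^2(\mathsf P_\beta)$
into $\R\oplus L^2(\mathsf M)$, and \eqref{e:ff} holds for all $F,G\in L^2(\mathsf P_\beta)$.
For $\beta=1,2,4$, the generator of the reversible diffusion of \cite{OT}, restricted to the orthogonal
complement of the constants, has purely absolutely continuous spectrum $(-\infty,0]$.
\end{theorem}

We do not prove that the range of this isometry contains all symmetric functions.

We turn to observables that need not be polynomials. For $R\ge1$, let $\cC_{d,R}$ be the set of
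$F\in\cC_d$ such that, for each $i$, $\partial_iF=0$ on $\{x_i\le-R\}$. The error bound below involves no
derivatives of $F$ or $G$.

\begin{theorem}\label{t:4}
Let $\beta>0$, $R\ge1$, and $d,M\in\N$.

\noindent{\rm(1)} There is a constant $C$ such that, for all $F,G\in\cC_{d,R}$ and $t\ge1$,
\begin{equation}\label{e:mix}
\Big|C_{F,G}(t)-\sum_{n=2}^{M-1}c_n(F,G)\,t^{-n}\Big|
\le C\,\langle F^4\rangle^{1/4}\langle G^4\rangle^{1/4}\,t^{-M}.
\end{equation}
{\rm(2)} Each $\A_i(0)$ has a smooth density $\varrho_i$. There are differential operators $P_n$ in $(u,v)$,
with coefficients in $\mathbb Q[\alpha,u,v]$ and independent of $i$ and $j$, such that
\begin{multline}\label{e:joint}
P(\A_i(0)\le u,\ \A_j(t)\le v)=P(\A_i(0)\le u)\,P(\A_j(0)\le v)\\
+\sum_{n=2}^{M-1}t^{-n}P_n\big[\varrho_i(u)\varrho_j(v)\big]+O(t^{-M})
\end{multline}
uniformly in $u,v\ge-R$. The first ones are
\[
P_2=\alpha,\qquad P_3=0,\qquad P_4=\alpha(u+v)+\tfrac12\alpha^2\partial_u\partial_v,\qquad
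P_5=4\alpha(1-\alpha).
\]
\end{theorem}

\section{Finite particle approximation}\label{s:3}

In this section, $\E$ and $\|\cdot\|_p$ refer to the ordered particles under \eqref{e:m}, and $F$ stands for
$F(X)$. For symmetric integrands, $\E$ coincides with $\int dm_N$. Constants $C$ may change from line to line
and never depend on $N$. We always take $N$ large enough.

\subsection{Moments and Wick polynomials}\label{s:31}

\begin{lemma}\label{l:mom}
For each $i$, there is $C$ such that $\|X_i\|_p\le Cp$ for all $p\ge1$.
For each polynomial $F$ on $\R^d$, there is $C$ such that
\begin{equation}\label{e:mom}
\|L_\bk F\|_2\le C^{|\bk|+1}|\bk|!\qquad\text{for all words }\bk .
\end{equation}
\end{lemma}

\begin{proof}
The density \eqref{e:m} is log-concave on $\{\lambda_1>\dots>\lambda_N\}$, so $X_i$ has a log-concave law
\cite{Pr}. These laws are tight in $N$ by \eqref{e:conv}. By Borell's lemma \cite{Bo}, they have uniform
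exponential tails, which gives the first claim.

Let $F$ have degree at most $D\ge1$, and let $\bk$ have length $r$ and sum $K$. The operator $L_k$ raises
degrees by $k-1$, so all intermediate degrees are at most $D+K$. Each application therefore multiplies the
$\ell^1$-norm of the coefficients by at most $D+K$. The polynomial $L_\bk F$ is zero or has degree at most
$D+K-r$. By the first claim and H\"older's inequality, $\|L_\bk F\|_2\le C(C(D+K))^{D+K}$.
This implies \eqref{e:mom}.
\end{proof}

By Lemma \ref{l:mom} and \eqref{e:conv}, means and two-time covariances of functions in $\cC_d$ converge to
those of $\A$.

For a polynomial $P$ on $\R^N$, let $P^{ij}$ be obtained by exchanging $\lambda_i$ and $\lambda_j$.
The Dunkl operators and their Laplacian are
\[
\D_iP=\frac{\partial P}{\partial\lambda_i}+\frac\beta2\sum_{j\ne i}\frac{P-P^{ij}}{\lambda_i-\lambda_j},
\qquad \Delta_\D=\sum_i\D_i^2 .
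\]
We use the following standard facts \cite{Du,Ro}. The $\D_i$ commute, and $\Delta_\D$ commutes with
permutations. We have $[\Delta_\D,\lambda_i]=2\D_i$. On polynomials, the adjoint of $\alpha\ep^3\D_i$ in
$L^2(m_N)$ is $\lambda_i-\alpha\ep^3\D_i$. Finally,
\begin{equation}\label{e:dl}
\Delta_\D P=\Delta P+\beta\sum_{i<j}\Big(\frac{\partial_{\lambda_i}P-\partial_{\lambda_j}P}{\lambda_i-\lambda_j}
-\frac{P-P^{ij}}{(\lambda_i-\lambda_j)^2}\Big).
\end{equation}
We define the Wick polynomial of $P$ by $\W{P}=\exp(-\alpha\ep^3\Delta_\D/2)P$. The facts above give
\begin{gather}
\D_i\W{P}=\W{\D_iP},\qquad \W{\lambda_iP}=(\lambda_i-\alpha\ep^3\D_i)\,\W{P},\label{e:w1}\\
\int\W{\lambda_iP}\,\W{Q}\,dm_N=\alpha\ep^3\int\W{P}\,\W{\D_iQ}\,dm_N .\label{e:w2}
\end{gather}
By \eqref{e:w2}, Wick polynomials of homogeneous polynomials of different degrees are orthogonal.

Let $(v_i)_{i=1}^N$ be polynomials with $v_i^{ij}=v_j$. Then $\sum_i(\D_i-\lambda_i/(\alpha\ep^3))v_i$ is the
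divergence of the vector field $(v_i)$ with respect to $m_N$. We integrate by parts on
$\{\lambda_1>\dots>\lambda_N\}$. There is no boundary term, because the density vanishes on the walls.
For $F\in\cC_d$, we obtain
\begin{equation}\label{e:ibp}
\E\Big[F\sum_{i=1}^N(\lambda_i-\alpha\ep^3\D_i)v_i\Big]=\alpha\ep\sum_{i=1}^d\E[\partial_iF\;v_i].
\end{equation}

Let $\Pi_n$ be the orthogonal projection onto the Wick polynomials of the symmetric homogeneous polynomials of
degree $n$. Symmetric polynomials are dense in $L^2$ of the ordered particles, so $\sum_n\Pi_n$ is the
identity. We write $\nabla$ for the gradient in the variables $X$.

\begin{lemma}\label{l:spec}
{\rm(1)} If $Q$ is a polynomial on $\R^N$ of degree at most $n$, not necessarily symmetric, then
$\int|\nabla Q|^2dm_N\le\alpha^{-1}\ep n\int Q^2dm_N$.

\noindent{\rm(2)} For $F,G\in\cC_d$ and $t\ge0$,
\begin{gather}
\Cov\big(F(X^N(0)),G(X^N(t))\big)=\sum_{n\ge1}e^{-t\ep n}\,\E[\Pi_nF\;\Pi_nG],\label{e:sp}\\
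\sum_{n\ge1}\ep n\,\|\Pi_nF\|_2^2\le\alpha\,\E[|\nabla F|^2].\label{e:tight}
\end{gather}
\end{lemma}

\begin{proof}
Let $\cG=\alpha\ep^3\Delta_\D-\sum_i\lambda_i\partial_{\lambda_i}$. Since $\Delta_\D$ lowers degrees by two,
$\cG\W{P}=-n\W{P}$ if $P$ is homogeneous of degree $n$. From \eqref{e:dl} and integration by parts,
\[
-\ep\int Q\,\cG Q\,dm_N=\alpha\int|\nabla Q|^2dm_N
+\ep^4\sum_{i<j}\int\Big(\frac{Q-Q^{ij}}{\lambda_i-\lambda_j}\Big)^2dm_N .
\]
All singularities that occur here are integrable because $\beta>0$. The left-hand side is at most
$\ep n\int Q^2dm_N$, which proves (1).

On symmetric polynomials, $\ep\cG$ is the generator of \eqref{e:sde}. By It\^o's formula, the semigroup acts
on the range of $\Pi_n$ as multiplication by $e^{-t\ep n}$. This gives \eqref{e:sp}.
For $Q=\sum_{n\le n_0}\Pi_nF$, the corresponding partial sum in \eqref{e:tight} equals both
$\alpha\E[\nabla F\cdot\nabla Q]$ and $\alpha\E[|\nabla Q|^2]$. The Schwarz inequality yields \eqref{e:tight}.
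\end{proof}

\subsection{Asymptotic orthogonality}\label{s:32}

Let $\Lambda=\R[p_1,p_2,\dots]$ and $V=\Lambda[x]$, graded by $\deg x=1$ and $\deg p_l=l$.
Their homogeneous parts are denoted by $\Lambda_n$ and $V_n$. We declare the monomials orthogonal, with
\[
\Big\|x^k\prod_l p_l^{m_l}\Big\|^2=\prod_l(\alpha l)^{m_l}m_l!\,.
\]
We denote this inner product by $(\cdot,\cdot)$; it does not depend on $N$. The adjoint of multiplication by
$p_l$ is $p_l^*=\alpha l\,\partial/\partial p_l$. Let $S$ be multiplication by $x$, which is an isometry.
We set
\[
\Gamma=\sum_{l\ge1}l\,x^{l-1}\frac{\partial}{\partial p_l},\qquad T=\sum_{l\ge1}S^lp_l^*,\qquad
\mathsf L=(\alpha-1)x\frac{\partial}{\partial x}+T+T^*,\qquad \mathsf B=S^*\mathsf L .
\]
We have $\sum_l\|p_l^*v\|^2\le\alpha n\|v\|^2$ on $V_n$, with equality on $\Lambda_n$. Only $l\le n$
contribute, so $\|Tv\|^2\le\alpha n^2\|v\|^2$ on $V_n$. Hence
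\begin{equation}\label{e:op}
\alpha\|\Gamma q\|^2=n\|q\|^2\quad(q\in\Lambda_n),\qquad
\|\mathsf Bv\|\le Cn\|v\|\quad(v\in V_n).
\end{equation}

For $v\in V$, let $v_i$ be the polynomial obtained by substituting $x=\lambda_i$ and
$p_l=\sum_j\lambda_j^l$. For $k\ge1$,
\[
\sum_{j\ne i}\frac{\lambda_i^k-\lambda_j^k}{\lambda_i-\lambda_j}
=(N-k)\lambda_i^{k-1}+\sum_{b=1}^{k-1}\lambda_i^{k-1-b}p_b .
\]
From this and $\partial q/\partial\lambda_i=(\Gamma q)_i$ for $q\in\Lambda$, we deduce
\begin{equation}\label{e:DV}
\alpha\ep^3\D_iv_i=\big((S^*+\ep^3\mathsf B)v\big)_i .
\end{equation}
The term $S^*$ comes from the factor $N$ above and represents the mean force of the other particles.
Combining \eqref{e:w1}, \eqref{e:DV} and $\lambda_i=2+\ep^2X_i$, we obtain
\begin{equation}\label{e:main}
\W{\big((S-2+S^*)v\big)_i}=\ep^2X_i\,\W{v_i}-\ep^3\,\W{(\mathsf Bv)_i}.
\end{equation}
This identity expresses the cancellation of the two divergent terms in \eqref{e:sde}.

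On $\Lambda_n$, the next lemma also follows from the known norms of the generalized Hermite polynomials
\cite{BF}. We give a direct proof.

\begin{lemma}\label{l:gram}
Let $[u,v]=N^{-1}\sum_i\int\W{u_i}\,\W{v_i}\,dm_N$. For $v\in V_n$,
\[
\big|[v,v]-\|v\|^2\big|\le\big(e^{Cn^2/N}-1\big)\|v\|^2 .
\]
\end{lemma}

\begin{proof}
By \eqref{e:w2} and \eqref{e:DV}, $[Su,v]=[u,(S^*+\ep^3\mathsf B)v]$. For $q\in\Lambda_n$, Euler's identity
$nq=\sum_i\lambda_i(\Gamma q)_i$ and \eqref{e:w2} give $n[q,q]=\alpha[\Gamma q,\Gamma q]$.
Let $\delta_n$ be the norm of the symmetric form $[\cdot,\cdot]-(\cdot,\cdot)$ on $V_n$. Then $\delta_0=0$.
Write $v\in V_n$ as $v=q+Su$ with $q\in\Lambda_n$ and $u\in V_{n-1}$. Since $S^*q=0$,
\[
[v,v]=\frac\alpha n[\Gamma q,\Gamma q]+[u,u]+\ep^3[u,\mathsf B(2q+Su)].
\]
Using \eqref{e:op} and $\|v\|^2=\|q\|^2+\|u\|^2$, we obtain
$\delta_n\le\delta_{n-1}+(1+\delta_{n-1})Cn/N$. The claim follows by induction.
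\end{proof}

For $\bl=(l_1,\dots,l_m)\in\N^m$, let $p_\bl=p_{l_1}\cdots p_{l_m}$ and $f^N_F(\bl)=\E[F\,\W{p_\bl}]$.
For $n\ge1$ and functions of tuples, symmetric or not, we set
\[
(f,f')_n=\sum_{m\ge1}\frac1{\alpha^mm!}\sum_{\bl\in\N^m,\ |\bl|=n}\frac{f(\bl)f'(\bl)}{l_1\cdots l_m},
\qquad |f|_n^2=(f,f)_n .
\]
Define $\hat F_n\in\Lambda_n$ by $(\hat F_n,q)=\E[F\,\W{q}]$ for $q\in\Lambda_n$. Expanding in monomials, we
see that $(\hat F_n,\hat G_n)=(f^N_F,f^N_G)_n$. If $\mathsf G$ is the operator of $[\cdot,\cdot]$ on
$\Lambda_n$, then $\E[\Pi_nF\,\Pi_nG]=(\hat F_n,\mathsf G^{-1}\hat G_n)$. For fixed $E$, Lemma \ref{l:gram}
gives $\mathsf G=1+O(\ep)$ uniformly in $n\le E/\ep$. Hence, uniformly in such $n$,
\begin{equation}\label{e:gram}
\E[\Pi_nF\;\Pi_nG]=(\hat F_n,\hat G_n)+O(\ep)\,\|\Pi_nF\|_2\|\Pi_nG\|_2 .
\end{equation}

\subsection{Estimates of the form factors}\label{s:33}

For $F\in\cC_d$, $k\ge0$ and $l\ge1$, let
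\[
g^N_{F,k}(l,\bl)=\alpha\ep\sum_{i=1}^d\E\big[X_i^k\,\partial_iF\;\W{\lambda_i^{l-1}p_\bl}\big],
\qquad g^N_{F,k}(0,\bl)=0 .
\]
By definition, $g^N_{F,k}(1,\bl)=\alpha\ep f^N_{L_kF}(\bl)$. By \eqref{e:w1} and \eqref{e:ibp},
$f^N_F(l,\bl)=g^N_{F,0}(l,\bl)$. We multiply \eqref{e:main} for $v=x^{s-1}p_\bl$ by
$\alpha\ep X_i^k\partial_iF$, sum over $i$, and take expectations. For $s\ge1$, this yields
\[
g^N_{F,k}(s+1,\bl)-2g^N_{F,k}(s,\bl)+g^N_{F,k}(s-1,\bl)
=\big(\ep^2g^N_{F,k+1}-\ep^3\cB^\sharp g^N_{F,k}\big)(s,\bl),
\]
where
\begin{multline}\label{e:Bs}
\cB^\sharp g(s,\bl)=(\alpha-1)(s-1)g(s-1,\bl)+\sum_{b=1}^{s-2}g(s-1-b,b,\bl)\\
+\alpha\sum_jl_j\,g(s-1+l_j,\bl^j).
\end{multline}
Summing twice, we obtain
\begin{equation}\label{e:recN}
g^N_{F,k}(l,\bl)=\alpha\ep l\,f^N_{L_kF}(\bl)
+\sum_{s=1}^{l-1}(l-s)\big(\ep^2g^N_{F,k+1}-\ep^3\cB^\sharp g^N_{F,k}\big)(s,\bl).
\end{equation}
Every tuple on the right-hand side has sum less than $l+|\bl|$, so the iteration of \eqref{e:recN} terminates.
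We thus have
\begin{equation}\label{e:sum}
f^N_F(\bl)=\sum_{w}\ep^wf^{N,w}_F(\bl),
\end{equation}
with finitely many nonzero terms for each $\bl$. Here $f^{N,w}_F$ and $g^{N,w}_{F,k}$ are defined like
$f^w_F$ and $g^w_{F,k}$, with $\E[F]$ in place of $\langle F\rangle$ and with \eqref{e:rec} replaced by
\begin{equation}\label{e:recw}
g^{N,w}_{F,k}(l,\bl)=\alpha l\,f^{N,w-1}_{L_kF}(\bl)
+\sum_{s=1}^{l-1}(l-s)\big(g^{N,w-2}_{F,k+1}-\cB^\sharp g^{N,w-3}_{F,k}\big)(s,\bl).
\end{equation}
After multiplication by $\ep^w$, the sums in \eqref{e:recw} and \eqref{e:Bs} are Riemann sums for the
integrals in \eqref{e:rec} and \eqref{e:B}. Moreover, $\E[L_\bk F]\to\langle L_\bk F\rangle$.
By induction in $w$, carried out for the $f$'s and $g$'s together, we have for all $w$, $m$ and $E$
\begin{equation}\label{e:term}
\lim_{N\to\infty}\ \max_{\bl\in\N^m,\ |\bl|\le E/\ep}\big|\ep^wf^{N,w}_F(\bl)-f^w_F(\ep\bl)\big|=0 .
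\end{equation}
The next lemma allows us to sum \eqref{e:term} over $w$.

\begin{lemma}\label{l:bound}
Let $F$ be a polynomial. There is $C$ such that the following hold for all $w,m,n\ge1$ and $\bl\in\N^m$.
If $m>w$, then $f^{N,w}_F(\bl)=0$. Otherwise,
\begin{equation}\label{e:b1}
|f^{N,w}_F(\bl)|\le C^ww^{2w/3}\;l_1\cdots l_m\,\frac{|\bl|^{w-m}}{(w-m)!}.
\end{equation}
Furthermore, $|f^{N,w}_F|_n\le b_w\,n^{w-1/2}$, where $b_w=C^ww^{-w/3}$.
\end{lemma}

\begin{proof}
Equation \eqref{e:recw} involves five operations on a function $h$ of tuples. Each produces a function that
vanishes at $\emptyset$. Its value at $(l,\bl)$ is
\[
\text{(i) }\ \alpha l\,h(\bl),\qquad \text{(ii) }\ \sum_{s=1}^{l-1}(l-s)h(s,\bl),
\]
or, for (iii)--(v), the expression (ii) with $h$ replaced by the first, second or third term of
$-\cB^\sharp h$. We give these operations the weights $1,2,3,3,3$. Then $f^{N,w}_F$ is a sum of at most $5^w$
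terms $\E[L_\bk F]\,h$. Here $h$ is obtained from $\mathbf 1_{\{\emptyset\}}$ by operations of total weight
$w$, and $|\bk|$ is the number of operations (ii).

We say that $h$ has type $(w_0,H)$ if it vanishes on tuples of length greater than $w_0$ and if, on tuples of
length $m\le w_0$,
\[
|h(\bl)|\le H\,l_1\cdots l_m\,|\bl|^{\tau}/\tau!,\qquad \tau=w_0-m .
\]
The function $\mathbf 1_{\{\emptyset\}}$ has type $(0,1)$, and (i) changes $(w_0,H)$ into
$(w_0+1,\alpha H)$. For the other operations, put $n=l+|\bl|$, $n_s=s+|\bl|$ and $\pi=\prod_jl_j$.
For integers $\tau\ge0$,
\begin{equation}\label{e:el}
\sum_{s=1}^{l-1}(l-s)\frac{n_s^\tau}{\tau!}\le\frac{n^{\tau+2}}{(\tau+2)!},\qquad
\sum_{s=1}^{l-1}\frac{n_s^\tau}{\tau!}\le\frac{n^{\tau+1}}{(\tau+1)!}.
\end{equation}
The first inequality holds because the second difference of $y^{\tau+2}$ at $y\ge1$ is at least
$(\tau+2)(\tau+1)y^\tau$. The second follows by comparison with an integral.

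Let $\tau$ be the exponent of the tuple at which $h$ is evaluated. In (ii), (iii), (iv) and (v), the factor
that multiplies $l-s$ is bounded respectively by
\[
Hl\pi\frac{n_s^\tau}{\tau!},\qquad |\alpha-1|Hl\pi\frac{n_s^{\tau+1}}{\tau!},\qquad
Hl\pi\frac{n_s^{\tau+2}}{\tau!},\qquad \alpha w_0H\pi\frac{n_s^{\tau+1}}{\tau!}.
\]
For (iv), we used $\sum_b(s-1-b)b\le s^3\le ln_s^2$. For (v), we used $s-1+l_j\le n_s$ and the fact that at
most $w_0$ terms are nonzero. We apply the first inequality of \eqref{e:el} to (ii)--(iv). To (v), we apply
$l-s\le l$ and the second inequality. The new exponents are $\tau+2$, $\tau+3$, $\tau+4$ and $\tau+2$, and the
length of the tuple changes by $0$, $0$, $-1$ and $1$. Hence (ii) yields type $(w_0+2,H)$, and each of
(iii)--(v) yields type $(w_0+3,Cw^2H)$.

If $j$ operations of weight $3$ are used, then $2|\bk|+3j\le w$, so $|\bk|+2j\le2w/3$.
By \eqref{e:mom}, $|\E[L_\bk F]|\le C^ww^{|\bk|}$. Collecting these bounds, we obtain \eqref{e:b1}.

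Finally,
\[
\sum_{\bl\in\N^m,\ |\bl|=n}l_1\cdots l_m=\binom{n+m-1}{2m-1}\le\frac{n^{2m-1}}{(2m-1)!}\le\frac{n^{2m-1}}{m!}.
\]
Together with \eqref{e:b1} and $m!\,(w-m)!\ge2^{-w}w!$, this gives
$|f^{N,w}_F|_n\le C^ww^{2w/3}n^{w-1/2}/w!$, which implies the last claim.
\end{proof}

\subsection{Logarithmic derivatives}\label{s:34}

The rest of Section \ref{s:3} is needed only for Theorem \ref{t:4}. We set
\[
Y=\sum_{j=1}^N\psi(X_j)+N^{1/3},\qquad \psi(y)=\frac{y}{1+y^2},\qquad Z=\sum_{j=1}^N\frac1{1+X_j^2}.
\]
Let $s_N(z)=N^{-1}\sum_j(\lambda_j-z)^{-1}$, and let $s(z)$ be the same transform of the semicircle law.
By \cite[Theorem 1.1 and Remark 1.3]{BMP}, for every $\beta>0$ and $p<\infty$, we have
$\|s_N(z)-s(z)\|_p\le C_p/(N\eta)$ for $z=2+\mathrm i\eta$ with $\eta>0$ small. Take $\eta=\ep^2$. Then
$Y+\mathrm iZ=N^{1/3}(s_N(z)+1)$ and $s(z)=-1+O(\ep)$. Hence
\begin{equation}\label{e:YZ}
\sup_N\big(\|Y\|_p+\|Z\|_p\big)<\infty\qquad\text{for all }p<\infty .
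\end{equation}
For $E>0$, we define the seminorm
\[
\|F\|_{[E]}=\Big\|\sum_{0\le n\le E/\ep}\Pi_nF\Big\|_2 .
\]

\begin{lemma}\label{l:log}
For all $d$, $R$ and $r$, there is $C$ such that, for all $F\in\cC_{d,R}$ and all words $\bk$ of length $r$,
\[
\|L_\bk F\|_{[1]}\le C^{|\bk|+1}|\bk|!\;\|F\|_4 .
\]
\end{lemma}

\begin{proof}
Take a smooth $\chi$ that equals $1$ on $[-R,\infty)$ and $0$ on $(-\infty,-R-1]$. Put
$\varphi_k(x)=\chi(x)x^k$ and $\tilde L_k=\sum_{i=1}^N\varphi_k(X_i)\,\partial/\partial X_i$.
The operator $L_k$ preserves $\cC_{d,R}$ and coincides with $\tilde L_k$ there. Let $Q$ be a symmetric
polynomial of degree at most $1/\ep$. Integration by parts gives
\begin{equation}\label{e:adj}
\E[Q\,L_\bk F]=(-1)^r\,\E\big[F\,(\tilde L_{k_1}+\mathrm d_{k_1})\cdots(\tilde L_{k_r}+\mathrm d_{k_r})Q\big],
\end{equation}
where the logarithmic derivative $\mathrm d_k$ is the smooth function
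\[
\mathrm d_k=\sum_i\varphi_k'(X_i)+\beta\sum_{i<j}\frac{\varphi_k(X_i)-\varphi_k(X_j)}{X_i-X_j}
-\beta\sum_i\varphi_k(X_i)\Big(N^{1/3}+\frac{\ep X_i}2\Big).
\]
Substituting $N^{1/3}=Y-\sum_j\psi(X_j)$, we rewrite this as
\[
\mathrm d_k=\sum_i\Big(\big(1-\tfrac\beta2\big)\varphi_k'(X_i)
-\beta\big(Y+\tfrac{\ep}2X_i\big)\varphi_k(X_i)\Big)+\frac\beta2\sum_{i,j}\kappa_k(X_i,X_j),
\]
where
\[
\kappa_k(x,y)=\frac{\varphi_k(x)-\varphi_k(y)}{x-y}+\varphi_k(x)\psi(y)+\varphi_k(y)\psi(x).
\]

Let $U=R+2+\max\{X_1,0\}$. For $x,y\le U$, we claim that the derivatives of $\kappa_k$ of order at most $r$
are bounded by
\[
C^{k+1}U^{k+C}(1+x^2)^{-1}(1+y^2)^{-1}.
\]
If $x,y\ge-2R-2$, this follows from the bounds on the derivatives of $\varphi_k$ on $[-R-1,U]$.
If $x,y\le-R-1$, then $\kappa_k=0$. If $y\le-2R-2$ and $x\ge-R-1$, then $x-y\ge|y|/2$ and
\[
\kappa_k(x,y)=\frac{\varphi_k(x)(1+xy)}{(x-y)(1+y^2)},
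\]
which gives the claim. The remaining case is symmetric.

At most $2U^2Z$ particles lie in $[-R-1,\infty)$, and the operators $\tilde L_k$ act only on these.
We expand the product in \eqref{e:adj} by the Leibniz rule, and apply the Schwarz inequality to the sums that
contain derivatives of $Q$. We find
\[
\big|(\tilde L_{k_1}+\mathrm d_{k_1})\cdots(\tilde L_{k_r}+\mathrm d_{k_r})Q\big|
\le C^{|\bk|+1}U^{|\bk|+C}(1+|Y|+Z)^{C}\sum_{q=0}^r|\nabla^qQ| .
\]
By repeated use of Lemma \ref{l:spec} (1), $\|\nabla^qQ\|_2\le\alpha^{-q/2}\|Q\|_2$.
By Lemma \ref{l:mom}, $\|U^{|\bk|+C}\|_8\le C^{|\bk|+1}|\bk|!$. H\"older's inequality and \eqref{e:YZ} now
bound \eqref{e:adj} by $C^{|\bk|+1}|\bk|!\,\|F\|_4\|Q\|_2$. Taking the supremum over $Q$ with $\|Q\|_2=1$
proves the lemma.
\end{proof}

\subsection{Key estimate}\label{s:35}

\begin{proposition}\label{p:key}
There is $C$ depending only on $\beta$ such that, for all large $N$, all $F\in\cC_d$, and all $0<E\le1$,
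\begin{equation}\label{e:key}
\|F\|_{[E]}\le|\E[F]|+C\sum_{k\ge0}\frac{E^{2k+1}}{(2k)!}\,\|L_kF\|_{[E]} .
\end{equation}
\end{proposition}

\begin{proof}
Let $\hat F=\sum_n\hat F_n$, regarded as a formal series. Define formal series $\omega_k\in\prod_nV_n$ by
\[
(\omega_k,v)=\sum_{i=1}^d\E\big[X_i^k\,\partial_iF\;\W{v_i}\big]\qquad(v\in V).
\]
The part of $\omega_k$ that does not contain $x$ is $(1-SS^*)\omega_k=\widehat{L_kF}$.
By \eqref{e:main}, $(S^*-2+S)\omega_k=\ep^2\omega_{k+1}-\ep^3\mathsf B^*\omega_k$.
Applying $S$, we obtain
\[
\omega_k=(1-x)^{-2}\widehat{L_kF}+\mathsf A\big(\ep^2\omega_{k+1}-\ep^3\mathsf B^*\omega_k\big),
\qquad \mathsf A=x(1-x)^{-2}.
\]
Both $\mathsf A$ and $\mathsf B^*$ raise degrees, so the iteration terminates in each degree. Thus
\begin{equation}\label{e:om}
\omega_0=\sum_{k,j\ge0}\ep^{2k+3j}\,\mathsf A_{k,j}\,(1-x)^{-2}\widehat{L_kF},
\end{equation}
where $\mathsf A_{k,j}$ is the sum of the $\binom{k+j}{j}$ products of $k$ factors $\mathsf A$ and $j$ factors
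$-\mathsf A\mathsf B^*$.

Let $1\le n\le1/\ep$ be an integer, and let $\|\cdot\|_{<n}$ denote the norm of the part of degree less than
$n$. For this seminorm, multiplication by a power of $x$ has norm at most $1$, and $\mathsf B^*$ has norm at
most $Cn$ by \eqref{e:op}. The coefficients of $\mathsf A^q$ in degrees less than $n$ are nonnegative, and
their sum is $\binom{n-1+q}{2q}\le n^{2q}/(2q)!$. Expanding each $\mathsf A$ in powers of $x$, we see that the
norm of $\mathsf A_{k,j}$ is at most
\[
\binom{k+j}{j}\frac{(Cn)^jn^{2k+2j}}{(2k+2j)!}\le\frac{n^{2k}}{(2k)!}\,\frac{(Cn^3)^j}{j!}.
\]
The subspaces $x^l\Lambda$ are orthogonal, so
$\|(1-x)^{-2}\widehat{L_kF}\|_{<n}\le n^{3/2}\|\widehat{L_kF}\|_{<n}$. Since $\ep n\le1$, \eqref{e:om} yields
\begin{equation}\label{e:om2}
\|\omega_0\|_{<n}\le Cn^{3/2}\sum_{k\ge0}\frac{(\ep n)^{2k}}{(2k)!}\,\|\widehat{L_kF}\|_{<n}.
\end{equation}

For $q\in\Lambda_m$, Euler's identity, \eqref{e:w1} and \eqref{e:ibp} give
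$m(\hat F,q)=\alpha\ep(\omega_0,\Gamma q)$. By \eqref{e:op}, $\|\hat F_m\|$ is at most $\ep(\alpha/m)^{1/2}$
times the norm of the part of $\omega_0$ of degree $m-1$. Together with \eqref{e:om2}, this shows that
\[
\Big(\sum_{n/2<m\le n}\|\hat F_m\|^2\Big)^{1/2}
\le C\sum_{k\ge0}\frac{(\ep n)^{2k+1}}{(2k)!}\,\|\widehat{L_kF}\|_{<n}.
\]
We sum this over the positive integers $n=\lfloor2^{-i}E/\ep\rfloor$, $i\ge0$. By \eqref{e:gram},
$\|\hat F_m\|$ and $\|\Pi_mF\|_2$ agree up to a factor $2$ for $m\le1/\ep$, and likewise for $L_kF$.
Since $\Pi_0F=\E[F]$, we obtain \eqref{e:key}.
\end{proof}

\section{Proof of the main theorems}\label{s:4}

\subsection{Proof of Theorem \ref{t:1}: The exact formula}

By \eqref{e:term}, the bound \eqref{e:b1} holds for $f^w_F(\ba)$ with $\ba$ in place of $\bl$.
Hence $\sum_wf^w_F$ converges locally uniformly. By \eqref{e:sum}, \eqref{e:term} and \eqref{e:b1}, $f_F(\ba)$ is the
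limit of $f^N_F(\bl)$ as $\ep\bl\to\ba$. In particular, $f_F$ is symmetric.

Fix $E>0$ and $t\ge0$. From \eqref{e:gram} and \eqref{e:sum},
\begin{equation}\label{e:41}
\sum_{1\le n\le E/\ep}e^{-t\ep n}\,\E[\Pi_nF\;\Pi_nG]=\sum_{w,w'\ge1}I^N_{w,w'}+O(\ep),
\end{equation}
where
\[
I^N_{w,w'}=\ep^{w+w'}\sum_{1\le n\le E/\ep}e^{-t\ep n}\big(f^{N,w}_F,f^{N,w'}_G\big)_n .
\]
By Lemma \ref{l:bound}, $|I^N_{w,w'}|\le b_wb_{w'}E^{w+w'}$, which is summable over $w$ and $w'$.
For fixed $w$ and $w'$, only finitely many lengths $m$ contribute to $I^N_{w,w'}$. Each gives a Riemann sum
whose integrand is bounded, by \eqref{e:b1}. Using \eqref{e:term} and then homogeneity, we obtain
\begin{equation}\label{e:42}
\lim_{N\to\infty}I^N_{w,w'}=\int_{|\ba|\le E}f^w_Ff^{w'}_Ge^{-t|\ba|}d\mathsf M
=c_{w,w'}(F,G)\int_0^E\frac{y^{w+w'-1}e^{-ty}}{(w+w'-1)!}\,dy .
\end{equation}
Taking $t=0$ and $E=1$, we find $|c_{w,w'}(F,G)|\le(w+w')!\,b_wb_{w'}$. Hence $\sigma_{F,G}$ is entire.
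Taking $t=0$, $G=F$ and $w'=w$, we see that $\sum_wf^w_F$ converges in $L^2(\mathsf M)$ on $\{|\ba|\le E\}$.
By dominated convergence, \eqref{e:41} therefore tends to
\begin{equation}\label{e:43}
\int_{|\ba|\le E}f_Ff_G\,e^{-t|\ba|}\,d\mathsf M=\int_0^Ee^{-ty}\sigma_{F,G}(y)\,dy .
\end{equation}

By \eqref{e:tight} and Lemma \ref{l:mom}, the terms with $n>E/\ep$ contribute at most $C/E$ to \eqref{e:sp}.
Hence \eqref{e:43} differs from $C_{F,G}(t)$ by at most $C/E$. For $G=F$ and $t=0$, the left-hand side of
\eqref{e:43} is nondecreasing and bounded in $E$. Thus $f_F\in L^2(\mathsf M)$, and $\sigma_{F,F}$ is
nonnegative and integrable on $[0,\infty)$. By polarization, $\sigma_{F,G}$ is integrable. Letting
$E\to\infty$, we obtain \eqref{e:ff} and \eqref{e:lap}. \qed

\subsection{Proof of Theorems \ref{t:2} and \ref{t:3}: Covariances and the spectrum}

Let $F$ and $G$ be polynomials. In \eqref{e:lap}, the integral over $[1,\infty)$ is $O(e^{-t})$.
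Taylor's theorem on $[0,1]$ then gives
\begin{equation}\label{e:watson}
C_{F,G}(t)=\sum_{n=2}^{M-1}c_n(F,G)\,t^{-n}+O(t^{-M}).
\end{equation}
If $\bk$ has length $r\ge1$, then $L_\bk x_i$ is zero or an integer multiple of $x_i^{1+|\bk|-r}$, and
$1+|\bk|-r\le(\wt(\bk)-1)/2$. This gives the form of $c_n(x_i,x_j)$. The values in \eqref{e:cov} are computed in
Section \ref{s:5}. We have thus proved Theorem \ref{t:2}.

By Lemma \ref{l:mom}, each $\A_i(0)$ has an exponential moment. Hence the polynomials in finitely many
coordinates are dense in $L^2(\mathsf P_\beta)$. Formula \eqref{e:ff} with $t=0$ is the asserted isometry on
polynomials. Both the isometry and \eqref{e:ff} extend by continuity.

Let $\beta=1,2,4$, and let $\mathcal L$ be the generator of the diffusion of \cite{OT}. If
$\langle F\rangle=0$, then $\langle F\,e^{t\mathcal L}F\rangle=C_{F,F}(\beta t/4)$. By \eqref{e:ff} and the
uniqueness of Laplace transforms, the spectral measure of $F$ for $-\mathcal L$ is the image of
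$f_F^2\,\mathsf M$ under $\ba\mapsto\beta|\ba|/4$. It is therefore absolutely continuous. For
$F=x_1-\mu_{1,1}$, its density is a rescaling of the entire function $\sigma_{x_1,x_1}$, which is not
identically zero because $c_2=\alpha$. Its support is thus $[0,\infty)$. This proves Theorem \ref{t:3}. \qed

\subsection{Proof of Theorem \ref{t:4}: Two-time distributions}

We approximate $F$ by a polynomial with the same low-order form factors. For $F\in\cC_d$, let
$J(F)=(\langle L_\bk F\rangle)_{\wt(\bk)<M}$. This vector has finitely many entries, including
$\langle F\rangle$.

We claim that $J(\cC_d)$ is already the image of the polynomials. Let $\mathcal K$ be a finite linear
combination of the $L_\bk$ such that $\langle\mathcal KF\rangle=0$ for all polynomials $F$. By the exponential
moments, $\xi\mapsto\langle\mathcal Ke^{\mathrm i\xi\cdot x}\rangle$ is real analytic on $\R^d$. Its Taylor series
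at $0$ vanishes, so it vanishes identically. By Fourier inversion, $\langle\mathcal KF\rangle=0$ for smooth $F$
with compact support. A cut-off and dominated convergence extend this to $\cC_d$, which proves the claim.

Let $F\in\cC_{d,R}$ with $\langle F^4\rangle\le1$. Lemma \ref{l:log} gives $|J(F)|\le C$. Hence there is a
polynomial $\tilde F$, in a fixed bounded subset of a fixed finite-dimensional space, with
$J(\tilde F)=J(F)$. Put $H=F-\tilde F$. By Lemmas \ref{l:mom} and \ref{l:log} and by
$|\bk|!\le r^{|\bk|}\prod_jk_j!$, we have for large $N$
\begin{equation}\label{e:44}
|\E[L_\bk H]|\le\|L_\bk H\|_{[1]}\le C\prod_{j=1}^rC^{k_j}k_j!\qquad(r\le M).
\end{equation}
Let $0<E\le1$. We apply Proposition \ref{p:key} $M$ times to obtain
\[
\|H\|_{[E]}\le C\sum_{r<M}\ \sum_{k_1,\dots,k_r}\frac{E^{\wt(\bk)}}{\prod_j(2k_j)!}\,|\E[L_\bk H]|
+C\sum_{k_1,\dots,k_M}\frac{E^{\wt(\bk)}}{\prod_j(2k_j)!}\,\|L_\bk H\|_{[1]} .
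\]
The finitely many terms with $\wt(\bk)<M$ tend to zero as $N\to\infty$, because $J(H)=0$. The other terms sum
to at most $CE^M$, by \eqref{e:44} and $\sum_kC^kk!/(2k)!<\infty$. Thus
\[
\limsup_{N\to\infty}\|H\|_{[E]}\le CE^M .
\]
This also holds for $E>1$, because $\|H\|_2$ is bounded. By \eqref{e:sp} and Fatou's lemma,
\[
C_{H,H}(t)\le\limsup_{N\to\infty}\int_0^\infty te^{-tE}\,\|H\|_{[E]}^2\,dE\le Ct^{-2M}.
\]
By \eqref{e:sp} and the Schwarz inequality, $|C_{H,G}(t)|\le C_{H,H}(t)^{1/2}\langle G^2\rangle^{1/2}$ for all
$G\in\cC_d$.

Now let $G\in\cC_{d,R}$ with $\langle G^4\rangle\le1$, and construct $\tilde G$ in the same way. Then
\[
|C_{F,G}(t)-C_{\tilde F,\tilde G}(t)|\le Ct^{-M}.
\]
For $n<M$, the coefficient $c_n(F,G)$ depends only on $J(F)$ and $J(G)$, so it equals
$c_n(\tilde F,\tilde G)$. Applying \eqref{e:watson} to $\tilde F$ and $\tilde G$, we obtain \eqref{e:mix}.

We next prove (2). Let $\varphi$ be smooth with compact support in $(-R,\infty)$. Lemma \ref{l:log} with
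$F=\varphi(x_i)$ and $\bk=(0,\dots,0)$ gives $|\E[\varphi^{(r)}(\A_i(0))]|\le C\sup|\varphi|$ for each $r$.
Since $R$ is arbitrary, all distributional derivatives of the law of $\A_i(0)$ are locally finite measures.
Hence this law has a smooth density $\varrho_i$.

Let $F_\delta\in\cC_{d,R+1}$ be a mollification of $\mathbf 1(x_i\le u)$ at scale $\delta<1$. For $r\ge1$,
integration by parts gives
\begin{equation}\label{e:ind}
\lim_{\delta\to0}\langle L_\bk F_\delta\rangle
=(-1)^r\,u^{k_1}\,\partial_u\,u^{k_2}\cdots\partial_u\,u^{k_r}\varrho_i(u),
\end{equation}
where each $\partial_u$ acts on everything to its right. We apply \eqref{e:mix} to $F_\delta$ and the
corresponding mollification of $\mathbf 1(x_j\le v)$. Both are bounded by $1$, so the error is uniform in
$\delta$, $u$ and $v$. Letting $\delta\to0$, we obtain \eqref{e:joint}. The operators $P_2,\dots,P_5$ follow
from \eqref{e:ind} and \eqref{e:c25} below. \qed

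\section{Appendix: The first terms of the recursion}\label{s:5}

On tuples of length one, \eqref{e:rec} gives $f^2_F(a)=0$ and
\begin{align*}
f^1_F(a)&=\alpha a\langle L_0F\rangle,&
f^3_F(a)&=\frac{\alpha a^3}{6}\langle L_1F\rangle,\\
f^4_F(a)&=\frac{\alpha(1-\alpha)a^4}{12}\langle L_0F\rangle,&
f^5_F(a)&=\frac{a^5}{120}\big(\alpha\langle L_2F\rangle-\alpha^2\langle L_0^2F\rangle\big).
\end{align*}
On longer tuples, the only terms with $w\le3$ that can be nonzero are
\[
f^2_F(a,b)=\alpha^2ab\,\langle L_0^2F\rangle,\qquad f^3_F(a,b,c)=\alpha^3abc\,\langle L_0^3F\rangle .
\]
Inserting these into \eqref{e:c}, we obtain $c_3=0$ and
\begin{equation}\label{e:c25}
\begin{gathered}
c_2=\alpha\langle L_0F\rangle\langle L_0G\rangle,\qquad
c_5=4\alpha(1-\alpha)\langle L_0F\rangle\langle L_0G\rangle,\\
c_4=\alpha\big(\langle L_1F\rangle\langle L_0G\rangle+\langle L_0F\rangle\langle L_1G\rangle\big)
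+\tfrac12\alpha^2\langle L_0^2F\rangle\langle L_0^2G\rangle .
\end{gathered}
\end{equation}

Let $F=x_i$ and $G=x_j$. Then $\langle L_kF\rangle=\mu_{i,k}$ and $L_0^2F=0$, so tuples of length at least two
contribute only to $c_n$ with $n\ge8$. Hence
\[
c_6=\alpha\,5!\Big(\frac{\mu_{i,2}+\mu_{j,2}}{120}+\frac{\mu_{i,1}\mu_{j,1}}{36}\Big).
\]
Together with \eqref{e:c25}, this gives \eqref{e:cov}.

We finally compare with \cite{ST} at the first order to which the second and third terms of \eqref{e:B}
contribute. Using $L_0L_1=L_1L_0+L_0$, we find
\[
f^4_F(a,b)=\alpha^2\Big(\frac{ab(a^2+b^2)}6\langle L_1L_0F\rangle-\frac{a^2b^2}2\langle L_0F\rangle\Big).
\]
For $\beta=2$ and $F=x_1$, this equals $-a^2b^2/2$, and \eqref{e:rec} gives
$f^7_F(a)=(\mu_{1,3}+1)a^7/7!$. Therefore
\[
c_8(x_1,x_1)=2(\mu_{1,3}+1)+14\mu_{1,1}\mu_{1,2}+\tfrac92
=2\mu_{1,3}+14\mu_{1,1}\mu_{1,2}+\tfrac{13}2,
\]
in agreement with the value obtained in \cite{ST} from the extended Airy kernel.

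\begin{thebibliography}{99}

\bibitem{AvM} M.~Adler, P.~van Moerbeke, \emph{PDEs for the joint distributions of the Dyson, Airy and Sine processes}, Ann. Probab. \textbf{33} (2005).

\bibitem{BF} T.~H.~Baker, P.~J.~Forrester, \emph{The Calogero--Sutherland model and generalized classical polynomials}, Comm. Math. Phys. \textbf{188} (1997).

\bibitem{BBF} R.~Basu, O.~Busani, P.~L.~Ferrari, \emph{On the exponent governing the correlation decay of the Airy$_1$ process}, Comm. Math. Phys. \textbf{398} (2023).

\bibitem{Bo} C.~Borell, \emph{Convex measures on locally convex spaces}, Ark. Mat. \textbf{12} (1974).

\bibitem{BFP} F.~Bornemann, P.~L.~Ferrari, M.~Pr\"ahofer, \emph{The Airy$_1$ process is not the limit of the largest eigenvalue in GOE matrix diffusion}, J. Stat. Phys. \textbf{133} (2008).

\bibitem{BMP} P.~Bourgade, K.~Mody, M.~Pain, \emph{Optimal local law and central limit theorem for $\beta$-ensembles}, Comm. Math. Phys. \textbf{390} (2022).

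\bibitem{CD} T.~Cabanal-Duvillard, \emph{Fluctuations de la loi empirique de grandes matrices al\'eatoires}, Ann. Inst. H. Poincar\'e Probab. Statist. \textbf{37} (2001).

\bibitem{CL} E.~C\'epa, D.~L\'epingle, \emph{Diffusing particles with electrostatic repulsion}, Probab. Theory Related Fields \textbf{107} (1997).

\bibitem{CE} L.~Chekhov, B.~Eynard, \emph{Matrix eigenvalue model: Feynman graph technique for all genera}, J. High Energy Phys. (2006), no.~12, 026.

\bibitem{Du} C.~F.~Dunkl, \emph{Differential-difference operators associated to reflection groups}, Trans. Amer. Math. Soc. \textbf{311} (1989).

\bibitem{GK} V.~Gorin, V.~Kleptsyn, \emph{Universal objects of the infinite beta random matrix theory}, J. Eur. Math. Soc. \textbf{26} (2024).

\bibitem{GXZ} V.~Gorin, J.~Xu, L.~Zhang, \emph{Airy$_\beta$ line ensemble and its Laplace transform}, arXiv:2411.10829.

\bibitem{GZ} V.~Gorin, L.~Zhang, \emph{Gaussian free field limit for the Airy$_\beta$ line ensemble}, arXiv:2611.05852.

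\bibitem{Ha} Z.~N.~C.~Ha, \emph{Fractional statistics in one dimension: view from an exactly solvable model}, Nuclear Phys. B \textbf{435} (1995).

\bibitem{HZ} J.~Huang, L.~Zhang, \emph{A convergence framework for Airy$_\beta$ line ensemble via pole evolution}, arXiv:2411.10586.

\bibitem{KO} Y.~Kawamoto, H.~Osada, \emph{Finite-particle approximations for interacting Brownian particles with logarithmic potentials}, J. Math. Soc. Japan \textbf{70} (2018).

\bibitem{La} B.~Landon, \emph{Edge scaling limit of Dyson Brownian motion at equilibrium for general $\beta\ge1$}, preprint (2020).

\bibitem{LX} B.~Landon, T.~Xian, \emph{Edge homogenization of Dyson Brownian motion and applications}, preprint (2025).

\bibitem{NS} M.~Nazarov, E.~Sklyanin, \emph{Integrable hierarchy of the quantum Benjamin--Ono equation}, SIGMA \textbf{9} (2013), 078.

\bibitem{OT} H.~Osada, H.~Tanemura, \emph{Infinite-dimensional stochastic differential equations arising from Airy random point fields}, arXiv:1408.0632, version of June 2024.

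\bibitem{PS} M.~Pr\"ahofer, H.~Spohn, \emph{Scale invariance of the PNG droplet and the Airy process}, J. Stat. Phys. \textbf{108} (2002).

\bibitem{Pr} A.~Pr\'ekopa, \emph{On logarithmic concave measures and functions}, Acta Sci. Math. (Szeged) \textbf{34} (1973).

\bibitem{RRV} J.~A.~Ram\'{\i}rez, B.~Rider, B.~Vir\'ag, \emph{Beta ensembles, stochastic Airy spectrum, and a diffusion}, J. Amer. Math. Soc. \textbf{24} (2011).

\bibitem{Ro} M.~R\"osler, \emph{Generalized Hermite polynomials and the heat equation for Dunkl operators}, Comm. Math. Phys. \textbf{192} (1998).

\bibitem{ST} G.~Shinault, C.~A.~Tracy, \emph{Asymptotics for the covariance of the Airy$_2$ process}, J. Stat. Phys. \textbf{143} (2011).

\bibitem{Wi} H.~Widom, \emph{On asymptotics for the Airy process}, J. Stat. Phys. \textbf{115} (2004).

\end{thebibliography}

\end{document}
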